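# Sharp convergence rates for Vandermonde integrals, transfinite diameters and Bergman measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bloom and Levenberg proved that normalized integrals of weighted Vandermonde determinants of degree $d$ in $\mathbb C^N$ converge to the weighted transfinite diameter. We prove that the rate is $O(\log d/d)$, in every dimension, when the extremal function is Hölder continuous and the Bernstein–Markov constants grow polynomially. Bergman measures converge to the equilibrium measure at the same rate against smooth test functions. Both rates are optimal, including the logarithm. Fekete points equidistribute at rate $\log d/d$ against smooth functions, and at rate $\sqrt{\log d/d}$ in Wasserstein distance.

## 1. Introduction

### Setting

Let $K\subset\mathbb C^N$ be compact. Let $w=e^{-Q}$ be an admissible weight: $w\ge0$ is upper semicontinuous on $K$ and $\{w>0\}$ is not pluripolar. Put
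$$V=\sup\{u:\ u\text{ psh on }\mathbb C^N,\ u\le\log^+|z|+O(1),\ u\le Q\text{ on }K\}.$$
With $dd^c=\frac i\pi\partial\bar\partial$, the equilibrium measure $\mu_{eq}=(dd^cV^*)^N$ is a probability measure on $K$ [ST, Appendix B].

Let $P_d$ be the space of polynomials of degree at most $d$, with norm $\|p\|_d=\sup_K|p|w^d$. Put
$$m_d=\dim P_d,\qquad h_d=m_d-m_{d-1},\qquad l_d=\tfrac N{N+1}\,d\,m_d.$$
Let $e_i=z^{\alpha(i)}$ be the monomials in graded lexicographic order. The weighted Chebyshev constant $Y(\alpha(i))$ is the distance from $e_i$ to $\operatorname{span}(e_j:j<i)$ in the norm $\|\cdot\|_{|\alpha(i)|}$.

For $x\in K^{m_d}$ and a probability measure $\mu$ on $K$, put
$$D_d(x)=|\det(e_i(x_j))|\prod_jw(x_j)^d,\qquad W_d=\max D_d,\qquad Z_d(\mu)=\int D_d^2\,d\mu^{\otimes m_d}.$$
The empirical measure of $x$ is $\mu_x=m_d^{-1}\sum\delta_{x_j}$. Maximizers of $D_d$ are called Fekete configurations. The Bernstein–Markov constant of $\mu$ is
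$$B_d(\mu)=\sup_{0\ne p\in P_d}\|p\|_d\big/\|pw^d\|_{L^2(\mu)}\in[1,\infty].$$
When it is finite, the Bergman measure is $\beta_d(\mu)=m_d^{-1}\sum|q_j|^2w^{2d}\mu$, where $(q_j)$ is an orthonormal basis of $P_d$ in $L^2(w^{2d}\mu)$.

### Known results

Bloom and Levenberg [BL] study the limits
$$\delta^w(K)=\lim W_d^{1/l_d},\qquad d^w(K)=\lim\Big(\prod_{|\alpha|=d}Y(\alpha)\Big)^{1/(dh_d)}.$$
Their Theorem 3.2 states that $Z_d(\mu)^{1/2l_d}\to\delta^w(K)$ if $\log B_d(\mu)=o(d)$. They conjectured that then $\beta_d(\mu)\to\mu_{eq}$. Berman and Boucksom [BB] identified $\delta^w$ in terms of the Monge–Ampère energy. With Witt Nyström [BBW], they proved the conjecture and the equidistribution of Fekete points. These results give no rate.

The best quantitative results I know are the following.

- **Any dimension.** Dinh, Ma and Nguyên [DMN] obtained power rates for the normalized determinants, with exponent at most $1/2$. For Fekete points of a domain with $C^2$ boundary, they obtained the rate $d^{-\gamma/36+\epsilon}$ against $C^\gamma$ functions, $0<\gamma\le2$. This gives $d^{-1/18+\epsilon}$ for smooth functions and $d^{-1/36+\epsilon}$ in Wasserstein distance. Their method was extended to other sets in [Vu, Ng, AN] and to random configurations in [DN].
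- **Dimension one.** On compact Riemann surfaces, for $C^2$ domains and Hölder weights, Wu [Wu] proved the rate $\log d/d$ for the determinants. He deduced the rate $\sqrt{\log d/d}$ for Fekete points against $C^2$ functions. His proof uses bosonization, which is specific to curves. Sharp deviation inequalities on curves are in [Be2].
- **Smooth positive metrics.** When $K$ is a whole projective manifold with a smooth, positively curved metric, Bergman kernel expansions are available [Ze]. In that case Lev and Ortega-Cerdà [LO] proved the optimal Wasserstein rate $d^{-1/2}$ for Fekete points. This case includes no compact subset of $\mathbb C^N$.

### New results

Define
$$\varpi(r)=\sup\{(V(z)-Q(x))^+:\ x\in K,\ |z-x|\le r\},\qquad \Lambda_d=\inf_{0<r\le1/d}\Big(\log\frac1r+d\,\varpi(r)\Big).$$
**We assume throughout that $\varpi(r)\to0$ as $r\to0$.** This is equivalent to the continuity of $V$, by Lemma 6 and the inequality $V\le Q$ on $K$. Then $\log d\le\Lambda_d=o(d)$. If $V$ is Hölder continuous, then $\Lambda_d=O(\log d)$. Put
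$$\varepsilon_d(\mu)=\frac{\Lambda_d+\log B_d(\mu)}d.$$

In Theorems 1–3, $d\ge2$, $\mu$ is any probability measure on $K$ with $B_d(\mu)<\infty$, and $C$ depends only on $(K,w)$.

**Theorem 1.**

(a) $|\log W_d-l_d\log\delta^w(K)|\le Cm_d\Lambda_d$.

(b) $|\log Z_d(\mu)-2l_d\log\delta^w(K)|\le Cm_d(\Lambda_d+\log B_d(\mu))$.

(c) $\big|\sum_{|\alpha|=d}\log Y(\alpha)-dh_d\log d^w(K)\big|\le Ch_d\Lambda_d$.

**Theorem 2.** For every $f$ in the Sobolev space $H^{N+1}(\mathbb R^{2N})$,
$$\Big|\int f\,d\beta_d(\mu)-\int f\,d\mu_{eq}\Big|\le C\,\varepsilon_d(\mu)\,\|f\|_{H^{N+1}}.$$

Let $\operatorname{dist}_W$ denote the $1$-Wasserstein distance.

**Theorem 3.** For every $x\in K^{m_d}$,
$$\operatorname{dist}_W(\mu_x,\mu_{eq})^2\le C\Big(\frac1{dm_d}\log\frac{W_d}{D_d(x)}+\frac{\Lambda_d}d\Big).$$
If $x$ is random with law $Z_d(\mu)^{-1}D_d^2\,\mu^{\otimes m_d}$, then for all $r>0$,
$$\operatorname{Prob}\big[\operatorname{dist}_W(\mu_x,\mu_{eq})^2>C(\varepsilon_d(\mu)+r)\big]\le e^{-2dm_dr}.$$
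Moreover, $\operatorname{dist}_W(\beta_d(\mu),\mu_{eq})\le C\sqrt{\varepsilon_d(\mu)}$.

**Corollary.** Suppose that $V$ is Hölder continuous.

1. If $B_d(\mu)$ grows at most polynomially, then
$$Z_d(\mu)^{1/2l_d}=\delta^w(K)+O\Big(\frac{\log d}d\Big),\qquad \|\beta_d(\mu)-\mu_{eq}\|_{H^{-N-1}}=O\Big(\frac{\log d}d\Big).$$
2. Fekete configurations $x$ satisfy
$$\|\mu_x-\mu_{eq}\|_{H^{-N-1}}=O\Big(\frac{\log d}d\Big),\qquad \operatorname{dist}_W(\mu_x,\mu_{eq})=O\Big(\sqrt{\frac{\log d}d}\Big).$$
The same holds for any interpolation nodes whose weighted Lebesgue constants grow at most polynomially.

For part 2, let $\mathrm{Leb}(x)=\sup_p\|p\|_d/\max_j|p(x_j)|w(x_j)^d$ be the Lebesgue constant. Then $B_d(\mu_x)\le\sqrt{m_d}\,\mathrm{Leb}(x)$, and the Lagrange basis shows that $\beta_d(\mu_x)=\mu_x$. For Fekete points, Cramer's rule gives $\mathrm{Leb}(x)\le m_d$. Now apply Theorems 2 and 3 to $\mu=\mu_x$.

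Section 7 extends Theorems 1(a), 1(b) and 3, for Hölder data, to all polarized projective manifolds. Section 8 checks the hypotheses for Lipschitz domains in $\mathbb R^N$ or $\mathbb C^N$ and proves sharpness.

Theorem 1 traps the determinant between two convexity inequalities, one due to Donaldson and one to Berndtsson and Berman. This avoids the losses caused by smoothing the weight. The main new step is Proposition 9. It computes the effect of inserting a linear factor into the determinant, with an error smaller by a factor of $d$ than the error in Theorem 1.

## 2. Determinants of norms

Let $F$ be a complex normed space with basis $f_1,\dots,f_M$. Define
$$\|f_1\wedge\dots\wedge f_M\|=\max\{|\det(\lambda_i(f_j))|:\ \lambda_i\in F^*,\ \|\lambda_i\|\le1\}.$$
For fewer vectors, we use the induced norm on their span. The following properties hold.

**(D1)** If $\|\cdot\|\le A\|\cdot\|'$, the wedge norms satisfy the same inequality with constant $A^M$.

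**(D2)** If the norm is the supremum of the moduli of a family of functionals, the $\lambda_i$ may be restricted to that family. To see this, optimize one row at a time. In particular, $W_d=\|e_1\wedge\dots\wedge e_{m_d}\|_d$. For a Hilbert norm, the squared wedge norm is the Gram determinant, by Hadamard's inequality.

**(D3)** There is a basis $(t_i)$ with $\|t_i\|\le1$ and $\|t_1\wedge\dots\wedge t_M\|=1$. Take the basis dual to maximizing functionals and use Cramer's rule. This is Auerbach's lemma.

**(D4)** Let $F'=\operatorname{span}(f_1,\dots,f_m)$ and $h=M-m$. Let bars denote classes in $F/F'$, with the quotient norm. Then
$$1\le\frac{\|f_1\wedge\dots\wedge f_M\|}{\|f_1\wedge\dots\wedge f_m\|\,\|\bar f_{m+1}\wedge\dots\wedge\bar f_M\|}\le\frac{M!}{m!}\le M^h.$$

Property (D4) is a block form of an inequality of Zaharjuta [Za]. For the lower bound, extend optimal functionals from $F'$ by Hahn–Banach, and pull back optimal functionals from $F/F'$. The resulting matrix is block triangular.

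For the upper bound, note that the ratio does not depend on the choice of $f_{m+1},\dots,f_M$. Choose them to be lifts, of norm at most $1$, of a basis of $F/F'$ as in (D3). Laplace expansion along these columns gives the factor $\binom Mh h!$.

## 3. An estimate on projective space

On $\mathbb P^n$, with homogeneous coordinates $y$, let $\omega=dd^c\log|y|$, so that $\int\omega^n=1$. Distance means the angle between lines. Two points at distance $r$ are related by a unitary map that moves every point by at most $r$.

For a bounded $\omega$-psh function $\phi$, put $\omega_\phi=\omega+dd^c\phi$ and
$$E(\phi)=\frac1{n+1}\sum_{j=0}^n\int\phi\,\omega_\phi^j\wedge\omega^{n-j}.$$
A path $(\phi_\tau)$ is a *subgeodesic* if $\phi_{\operatorname{Re}\zeta}(x)$ is $\omega$-psh jointly in $(x,\zeta)$. We use Bedford–Taylor integration by parts and the following standard facts [BB, BBGZ, Bn2, GZ].

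**(E1)** $\int(\psi-\phi)\,\omega_\psi^n\le E(\psi)-E(\phi)\le\int(\psi-\phi)\,\omega_\phi^n$. In particular, $E$ is increasing and $E(\phi+c)=E(\phi)+c$.

**(E2)** $E$ is convex along bounded subgeodesics. For bounded $\phi$ there is a subgeodesic $(\phi_\tau)_{0\le\tau\le1}$ from $0$ to $\phi$, the weak geodesic, with $E(\phi_\tau)=\tau E(\phi)$ and $\|\phi_\tau-\phi_{\tau'}\|_\infty\le|\tau-\tau'|\,\|\phi\|_\infty$.

**(E3)** For continuous $g$, the envelope $P(g)=\sup\{\psi\ \omega\text{-psh}:\psi\le g\}$ is $\omega$-psh, and $\omega_{P(g)}^n$ is carried by $\{P(g)=g\}$.

We also use Berndtsson's theorem [Bn1] in the following form.

**(B)** Let $F$ be a line bundle on a compact Kähler manifold $X$. Let $h_\tau$ be smooth metrics on $F$ such that $h_{\operatorname{Re}\zeta}$ is smooth and has semipositive curvature jointly in $(x,\zeta)$. Let $G_\tau$ be the Gram matrix of a fixed basis of $H^0(X,K_X\otimes F)$ for the canonical $L^2$ product given by $h_\tau$. Then $-\log\det G_\tau$ is convex.

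Let $S_d$ be the space of homogeneous polynomials of degree $d$, and let $M=\dim S_d$. For $s\in S_d$, write $|s|=|s(y)|/|y|^d$. For continuous $\phi$, put
$$\|s\|_\phi=\sup|s|e^{-d\phi},\qquad I_\phi(s)=\int|s|^2e^{-2(d+n+1)\phi}\,\omega^n,$$
$$\Lambda_d(\phi)=\|\phi\|_\infty+\inf_{0<r\le1/d}\Big(\log\frac1r+d\operatorname{osc}_r\phi\Big),$$
where $\operatorname{osc}_r$ is the modulus of continuity. For $d\ge2$,
$$e^{-C_n\Lambda_d(\phi)}I_\phi(s)\le\|s\|_\phi^2\le e^{C_n\Lambda_d(\phi)}I_\phi(s).\tag{1}$$
The left inequality is immediate. For the right one, move a given point to the origin of an affine chart by a unitary map. Then apply the submean inequality to $|s(1,z)|^2$ on the ball $|z|\le r\le1/d$, where $(1+|z|^2)^d\le e$.

**Proposition 4.** There are constants $c_n,C_n$ such that, for every continuous $\omega$-psh function $\phi$ and every $d\ge2$,
$$\Big|\log\Big\|\bigwedge_{|\alpha|=d}y^\alpha\Big\|_\phi+dM\,(E(\phi)+c_n)\Big|\le C_nM\Lambda_d(\phi).$$

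*Proof.* The case $n=0$ is trivial. Let $(s_i)$ be the basis $\sqrt{d!/\alpha!}\;y^\alpha$. It is orthonormal for the squared norm $M\int|s|^2\omega^n$, and $\sum|s_i|^2=1$. Put $\Delta=\|s_1\wedge\dots\wedge s_M\|_\phi$.

*Lower bound* (the convexity argument of Donaldson [Do]). Take $(t_i)$ as in (D3) and write $t=As$, so that $|\det A|=1/\Delta$. The singular value decomposition gives an orthonormal basis $(s_i')$ and real numbers $a_i$ with
$$\sum|t_i|^2=\sum e^{2a_i}|s_i'|^2,\qquad\sum a_i=-\log\Delta.$$
The path $\psi_\tau=\frac1{2d}\log\sum e^{2\tau a_i}|s_i'|^2$ is a smooth subgeodesic with $\psi_0=0$. Hence
$$E(\psi_1)\ge\frac{d}{d\tau}\Big|_{\tau=0}E(\psi_\tau)=\frac1d\sum a_i\int|s_i'|^2\omega^n=-\frac{\log\Delta}{dM}.$$
Since $\|t_i\|_\phi\le1$, we have $\psi_1\le\phi+\frac{\log M}{2d}$. Therefore
$$\log\Delta\ge-dME(\phi)-\tfrac12M\log M.\tag{2}$$

*Upper bound.* Put $k=d+n+1$, so that $S_d=H^0(K_{\mathbb P^n}\otimes\mathcal O(k))$. Let $\phi_\tau$ be the weak geodesic from $0$ to $\phi$. Let $G_\tau$ be the Gram matrix of $(s_i)$ for $MI_{\phi_\tau}$, and put $f(\tau)=-\log\det G_\tau$.

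The function $f$ is continuous, and it is convex by (B). Indeed, convolution over $U(n+1)$ and in $\tau$ produces smooth, uniformly bounded subgeodesics. They converge to $\phi_\tau$ in $L^1$ for each $\tau\in(0,1)$, so their Gram matrices converge.

We have $G_0=I$ and $\|\phi_\tau\|_\infty=O(\tau)$. By (E1) and (E2), as $\tau\to0$,
$$f(\tau)=2kM\int\phi_\tau\,\omega^n+O(\tau^2)\ge2kM\tau E(\phi)+O(\tau^2).$$
Convexity gives $f(1)\ge2kME(\phi)$. This inequality and its proof are due to Berman [Be1, Corollary 2]. Now (1), (D1) and $|E(\phi)|\le\|\phi\|_\infty$ give
$$\log\Delta\le-dME(\phi)+C_nM\Lambda_d(\phi).\tag{3}$$

*Change of basis.* Let $H(\theta)=-\sum\theta_j\log\theta_j$ on the standard simplex. Stirling's formula gives $\log(d!/\alpha!)=dH(\alpha/d)+O(\log d)$, uniformly in $\alpha$. The modulus of continuity of $H$ is $O(r\log(1/r))$. So the average of $H(\alpha/d)$ differs from the mean of $H$ on the simplex by $O(\log d/d)$. Thus
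$$\sum_{|\alpha|=d}\tfrac12\log(d!/\alpha!)=c_ndM+O(M\log d).$$
Together with (2) and (3), this proves the proposition. ∎

We next restrict to hyperplanes. Let $L$ be a linear form of norm $1$ on $\mathbb C^{N+1}$, and let $\Pi=\{L=0\}\cong\mathbb P^{N-1}$. Restriction identifies $S_d/LS_{d-1}$ with the $h_d$-dimensional space of forms of degree $d$ on $\Pi$. Let $\eta_\Pi$ be the wedge of the monomials of degree $d$ in unitary coordinates on $\ker L$. Let $E_\Pi(\phi)$ be the energy of $\phi|_\Pi$.

**Lemma 5.** Let $\phi$ be a continuous $\omega$-psh function on $\mathbb P^N$. In the quotient norm induced by $\|\cdot\|_\phi$,
$$\log\|\eta_\Pi\|=-dh_d\,(E_\Pi(\phi)+c_{N-1})+O(h_d\Lambda_d(\phi)).$$
The implied constant depends only on $N$ and $\|\phi\|_\infty$.

*Proof.* The quotient norm is at least $\|\cdot\|_{\phi|_\Pi}$. For the converse, consider the bounded, balanced, pseudoconvex domain
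$$\Omega=\{y\in\mathbb C^{N+1}:\ \log|y|+\phi([y])<0\}.$$
The Ohsawa–Takegoshi theorem [OT] says that every $L^2$ holomorphic function $s$ on $\Omega\cap\ker L$ has a holomorphic extension $\tilde s$ to $\Omega$ with
$$\int_\Omega|\tilde s|^2\le C\int_{\Omega\cap\ker L}|s|^2,$$
where $C$ depends only on the diameter of $\Omega$.

Let $s$ be homogeneous of degree $d$, and replace $\tilde s$ by its homogeneous component of degree $d$. This is still an extension, and its $L^2$ norm is no larger. In polar coordinates the inequality becomes $I_\phi(\tilde s)\le CI_{\phi|_\Pi}(s)$.

By (1), the quotient norm is therefore at most $e^{C\Lambda_d(\phi)}\|\cdot\|_{\phi|_\Pi}$. Conclude by (D1) and Proposition 4 on $\Pi$. ∎

## 4. Proof of Theorem 1

Identify $P_d$ with $S_d$ on $\mathbb P^N$ by homogenization, with $y=(1,z)$. From now on, $\phi=V-\frac12\log(1+|z|^2)$.

**Lemma 6.** The function $\phi$ extends to a continuous $\omega$-psh function on $\mathbb P^N$. It satisfies
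$$\Lambda_d(\phi)\le\Lambda_d+C,\qquad\omega_\phi^N=\mu_{eq},\qquad\|\cdot\|_d=\|\cdot\|_\phi.$$

*Proof.* By admissibility, $V^*$ is psh with logarithmic growth. Since $\varpi(r)\to0$, we have $V^*\le Q$ on $K$, so $V=V^*$. Also $V\ge\log^+|z|-C$. Thus $\phi$ extends to a bounded $\omega$-psh function.

We use a unitary version of Błocki's translation argument. Let $g$ be a unitary map moving points by at most $r\le1/C_1$, where $C_1\ge1$ is large and depends only on $K$. The function
$$\phi\circ g+\tfrac12\log(1+|z|^2)-\varpi(C_1r)-C_1r$$
is psh, has logarithmic growth, and is at most $Q$ on $K$. So it is at most $V$. Hence $\phi\circ g\le\phi+\varpi(C_1r)+C_1r$ on $\mathbb C^N$. Both sides are $\omega$-psh, so this holds on $\mathbb P^N$.

It follows that $\operatorname{osc}_r\phi\le\varpi(C_1r)+C_1r$. This gives continuity and the bound on $\Lambda_d(\phi)$.

Since $\phi$ is bounded, $\omega_\phi^N$ does not charge the hyperplane at infinity, so it equals $\mu_{eq}$. Finally, $|p|\le\|p\|_d\,e^{dV}$ on $\mathbb C^N$ and $V\le Q$ on $K$. This gives the equality of norms. ∎

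**Proof of (a).** By (D2), Proposition 4 and Lemma 6,
$$\log W_d=-dm_d(E(\phi)+c_N)+O(m_d\Lambda_d).\tag{4}$$
Since $\Lambda_d=o(d)$ and $l_d/(dm_d)$ is constant, the main term equals $l_d\log\delta^w(K)$.

**Proof of (b).** Expanding the determinants shows that $Z_d(\mu)$ is $m_d!$ times the Gram determinant of the monomials in $L^2(w^{2d}\mu)$. By (D1) and (D2), this gives the left inequality in
$$B_d(\mu)^{-2m_d}W_d^2\le Z_d(\mu)\le W_d^2.\tag{5}$$
The right inequality is trivial. Now apply (a).

**Proof of (c).** Take $L=y_0$, so that the quotient in Lemma 5 is $P_d/P_{d-1}$. Add the monomials of degree $d$ one at a time and apply (D4) in this quotient. This gives
$$\prod_{|\alpha|=d}Y(\alpha)\le\|\eta_\Pi\|\le h_d!\prod_{|\alpha|=d}Y(\alpha).$$
Apply Lemma 5 and identify the main term as in (a). ∎

## 5. Proof of Theorem 2

We need two lemmas. The first is the energy identity behind Rumely's formula; compare [Ru, BB].

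**Lemma 7.** Let $L$ be a linear form of norm $1$. Put $\ell(z)=L(1,z)$, $\Pi=\{L=0\}$ and $\Pi_0=\{y_0=0\}$. Then
$$N\big(E_\Pi(\phi)-E_{\Pi_0}(\phi)\big)=\int\log|\ell|\,d\mu_{eq}.$$

*Proof.* Put $v_L=\log(|L(y)|/|y|)$, so that $[\Pi]=\omega+dd^cv_L$. For a smooth $\omega$-psh function $\psi$, let $\Theta=\sum_{j=0}^{N-1}\omega_\psi^j\wedge\omega^{N-1-j}$. Then
$$NE_\Pi(\psi)=\int\psi\,[\Pi]\wedge\Theta=\int\psi\,\omega\wedge\Theta+\int v_L\,(\omega_\psi^N-\omega^N).$$
The integral $\int v_L\,\omega^N$ does not depend on $L$. Subtracting the same identity for $y_0$ gives
$$N(E_\Pi(\psi)-E_{\Pi_0}(\psi))=\int(v_L-v_{y_0})\,\omega_\psi^N.$$

Let $\psi\to\phi$ uniformly, using convolution over $U(N+1)$. The energies converge by (E1). For bounded $\omega$-psh $v$, integration by parts gives
$$\Big|\int v\,(\omega_\phi^N-\omega_\psi^N)\Big|\le2N\|\phi-\psi\|_\infty.$$
Applying this to $\max(v_L,-j)$ and letting $j\to\infty$ shows that it also holds for $v_L$. So the right side converges too. ∎

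The second lemma recovers a measure from the logarithmic potentials of its linear projections. Fix $R\ge1$ with $K\subset\{|z|\le R\}$.

**Lemma 8.** Let $\nu$ be a signed measure on $K$. For unit vectors $a\in\mathbb C^N$, put
$$U_a(\zeta)=\int\log|\zeta-\langle z,a\rangle|\,d\nu(z).$$
If $\|U_a\|_{L^2(|\zeta|<2R)}\le\varepsilon$ for all $a$, then $\|\nu\|_{H^{-N-1}}\le C\varepsilon$.

*Proof.* Let $\nu_a$ be the image of $\nu$ under $z\mapsto\langle z,a\rangle$. The Laplacian of $U_a$ is $2\pi\nu_a$. Take a cutoff $\chi$ supported in $|\zeta|<2R$ and equal to $1$ near $|\zeta|\le R$. For test functions $g$ on $\mathbb C$,
$$\Big|\int g\,d\nu_a\Big|=\frac1{2\pi}\Big|\int U_a\,\nabla^2(\chi g)\,dA\Big|\le C\varepsilon\|g\|_{H^2}.$$
Since $\widehat{\nu_a}(t)=\hat\nu(ta)$ for $t\in\mathbb C$, this says that
$$\int_{\mathbb C}|\hat\nu(ta)|^2(1+|t|^2)^{-2}\,dA(t)\le C\varepsilon^2.$$
Polar coordinates now give
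$$\int_{\mathbb C^N}\frac{|\hat\nu(\xi)|^2\,d\xi}{(1+|\xi|^2)^{N+1}}=c\int_{|a|=1}\int_{\mathbb C}\frac{|\hat\nu(ta)|^2\,|t|^{2N-2}}{(1+|t|^2)^{N+1}}\,dA(t)\,da\le C\varepsilon^2.\qquad∎$$

For the rest of this section put $m=m_{d-1}$. Note that $dh_d=Nm$.

**Proposition 9.** Let $\|\cdot\|_*$ be any norm on $P_d$ with $A^{-1}\|\cdot\|_d\le\|\cdot\|_*\le A\|\cdot\|_d$. For every nonzero $\ell\in P_1$,
$$\left|\frac1m\log\frac{\|\ell e_1\wedge\dots\wedge\ell e_m\|_*}{\|e_1\wedge\dots\wedge e_m\|_*}-\int\log|\ell|\,d\mu_{eq}\right|\le C\,\frac{\Lambda_d+\log A}d,$$
where $C$ depends only on $(K,w)$.

*Proof.* The statement is invariant under scaling of $\ell$, so assume that its homogenization $L$ has norm $1$. View $e_1,\dots,e_m$ as a basis of $S_{d-1}$. The numerator and denominator are then the norms of $\bigwedge Le_i$ and $\bigwedge y_0e_i$. Put
$$\theta_L=Le_1\wedge\dots\wedge Le_m\wedge\eta_\Pi\in\det S_d,$$
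using any lifts of the factors of $\eta_\Pi$.

A unitary change of variables carries $y_0$ to $L$, and it acts on both $\det S_{d-1}$ and $\det S_d$ by scalars of modulus one. Hence $\theta_L$ is a unimodular multiple of $\theta_{y_0}$. In particular, $\|\theta_L\|_*$ is *exactly* independent of $L$.

By (D4), (D1) and Lemmas 5 and 6,
$$\log\|\theta_L\|_*=\log\Big\|\bigwedge_iLe_i\Big\|_*-Nm\,(E_\Pi(\phi)+c_{N-1})+O\big(h_d(\Lambda_d+\log A)\big).$$
Subtract the same formula for $y_0$, divide by $m$, and apply Lemma 7. ∎

**Proof of Theorem 2.** Write $\varepsilon=\varepsilon_d(\mu)$. Choose the orthonormal basis $(q_j)$ so that $q_1,\dots,q_m$ span $P_{d-1}$, and put
$$\beta'=\frac1m\sum_{j\le m}|q_j|^2w^{2d}\mu.$$
The total variation of $\beta_d(\mu)-\beta'$ is at most $2h_d/m_d\le2N/d$. Since $H^{N+1}(\mathbb R^{2N})$ embeds in the bounded continuous functions, it suffices to treat $\nu=\beta'-\mu_{eq}$.

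For a bounded Borel function $g\ge0$ on $K$, put
$$G(g)=\det\Big(\int e_i\bar e_j\,g\,w^{2d}\,d\mu\Big)_{i,j\le m}.$$
Choose an orthonormal basis of $P_{d-1}$ that diagonalizes this Hermitian form, and apply Jensen's inequality to each eigenvalue. This gives
$$\int\log g\,d\beta'\le\frac1m\log\frac{G(g)}{G(1)}.\tag{6}$$

Fix $|a|=1$ and $|\zeta|<2R$. Put
$$\ell(z)=\zeta-\langle z,a\rangle,\qquad\rho=\max(|\ell|,1/d),\qquad b=\int\log|\ell|\,d\mu_{eq}.$$

First apply Proposition 9 to the norm $\|pw^d\|_{L^2(\mu)}$, with $A=B_d(\mu)$. Together with (6), it gives
$$\int\log|\ell|\,d\beta'\le\frac1{2m}\log\frac{G(|\ell|^2)}{G(1)}\le b+C\varepsilon.\tag{7}$$

Next apply it to the norm $\|pw^d/\rho\|_{L^2(\mu)}$. Since $1/d\le\rho\le3R$ on $K$, we may take $A=3RdB_d(\mu)$. Using $G(|\ell|^2\rho^{-2})\le G(1)$ and then (6), we get
$$b-C\varepsilon\le\frac1{2m}\log\frac{G(|\ell|^2\rho^{-2})}{G(\rho^{-2})}\le\frac1{2m}\log\frac{G(1)}{G(\rho^{-2})}\le\int\log\rho\,d\beta'.\tag{8}$$

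By (7) and (8),
$$|U_a(\zeta)|\le C\varepsilon+\int\log^+\frac1{d\,|\zeta-\langle z,a\rangle|}\,d\beta'(z).$$
For fixed $z$, the integrand has norm $c/d$ in $L^2(dA(\zeta))$. Minkowski's inequality gives $\|U_a\|_{L^2(|\zeta|<2R)}\le C\varepsilon$. Lemma 8 completes the proof. ∎

## 6. Proof of Theorem 3

We make the variational argument of [BBW] quantitative. Let $u$ be a smooth real function on $\mathbb P^N$ with $|u|\le1$ and Lipschitz constant at most $1$. For $0<t\le1$, put $\psi=P(\phi+tu)$.

If a unitary map $g$ moves points by at most $r$, then $\psi\circ g-\operatorname{osc}_r(\phi+tu)$ is a competitor in the envelope. Hence $\operatorname{osc}_r\psi\le\operatorname{osc}_r\phi+r$. Also $|\psi-\phi|\le1$. Therefore
$$\Lambda_d(\psi)\le\Lambda_d(\phi)+2.\tag{9}$$

We claim that
$$E(\psi)-E(\phi)\ge t\int u\,d\mu_{eq}-Ct^2.\tag{10}$$
Put $v=\psi-\phi$ and $\Theta=\sum_{j=0}^{N-1}\omega_\phi^j\wedge\omega_\psi^{N-1-j}$. Integration by parts gives
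$$I:=\int v\,(\omega_\phi^N-\omega_\psi^N)=\int dv\wedge d^cv\wedge\Theta\ge0,$$
$$J:=\int u\,(\omega_\phi^N-\omega_\psi^N)=\int du\wedge d^cv\wedge\Theta.$$
We have $v\le tu$, with equality $\omega_\psi^N$-almost everywhere by (E3). So $I\le tJ$.

Since $du\wedge d^cu\le C\omega$ and $\int\omega\wedge\Theta=N$, the Cauchy–Schwarz inequality gives $J^2\le CI\le CtJ$. Thus $0\le J\le Ct$. By (E1),
$$E(\psi)-E(\phi)\ge\int v\,\omega_\psi^N=t\int u\,d\mu_{eq}-tJ,$$
which proves (10).

Put $\sigma(x)=\frac1{dm_d}\log\frac{W_d}{D_d(x)}$. Since $w\le e^{-V}$ on $K$ and $\psi\le\phi+tu$,
$$D_d(x)\,e^{-dt\sum_ju(x_j)}\le\Big\|\bigwedge y^\alpha\Big\|_\psi.$$
Apply Proposition 4 to $\psi$, and use (4), (9) and (10). We obtain
$$t\int u\,d(\mu_{eq}-\mu_x)\le\sigma(x)+C\Lambda_d/d+Ct^2.$$
If $\sigma(x)+\Lambda_d/d>1$, the first assertion of the theorem is trivial. Otherwise take $t^2=\sigma(x)+\Lambda_d/d$. Every $1$-Lipschitz function on $K$ is, up to an additive constant and a fixed factor, a uniform limit of such functions $u$. Kantorovich duality gives the first assertion.

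By (5),
$$\operatorname{Prob}\Big[\sigma(x)>\frac{\log B_d(\mu)}d+r\Big]\le\frac{W_d^2\,B_d(\mu)^{-2m_d}\,e^{-2dm_dr}}{Z_d(\mu)}\le e^{-2dm_dr}.$$
This gives the second assertion.

Integrating in $r$ shows that the expectation of $\operatorname{dist}_W(\mu_x,\mu_{eq})^2$ is at most $C\varepsilon_d(\mu)$. The expectation of $\mu_x$ is $\beta_d(\mu)$ [BL, (4.2)]. The last assertion follows from the convexity of $\operatorname{dist}_W$. ∎

## 7. Projective manifolds

Let $\mathcal L$ be an ample line bundle on a connected projective manifold $X$ of dimension $n$. Fix a smooth metric on $\mathcal L$ whose Chern form $\omega$ is Kähler. Divide all mixed Monge–Ampère measures, and hence $E$, by $\int_X\omega^n$. Facts (E1)–(E3) hold in this setting. Let $s_1,\dots,s_M$ be a basis of $H^0(X,\mathcal L^d)$ that is orthonormal for $M\int|s|^2\omega^n$.

For a nonpluripolar compact set $K\subset X$ and a continuous function $q$ on $K$, put
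$$\phi=\sup\{\psi\ \omega\text{-psh}:\ \psi\le q\text{ on }K\},\qquad D_d(x)=|\det(s_i(x_j))|\,e^{-d\sum q(x_j)}.$$
Define $W_d$, $Z_d$, $B_d$ and $\beta_d$ as before, with $w=e^{-q}$ and $m_d=M$.

**Theorem 10.** If $\phi$ is Hölder continuous, then for large $d$,
$$\frac{\log W_d}{dM}=-E(\phi)+O\Big(\frac{\log d}d\Big),\qquad\frac{\log Z_d(\mu)}{2dM}=-E(\phi)+O\Big(\frac{\log(dB_d(\mu))}d\Big).$$
Theorem 3 holds with $\Lambda_d=\log d$ and $\mu_{eq}=\omega_\phi^n$. In particular, Fekete measures converge at rate $\sqrt{\log d/d}$ in Wasserstein distance.

*Proof.* As before, the weighted supremum norm on $K$ equals $\|\cdot\|_\phi$. The Bergman kernel expansion [Ze] gives $\kappa:=\sum|s_i|^2=1+O(1/d)$ in $C^2(X)$. Three changes to the preceding proofs are needed.

*Inequality (2).* Now $\psi_0=\frac1{2d}\log\kappa=O(d^{-2})$ in $C^2$. The derivative of $E(\psi_\tau)$ at $0$ is
$$\frac1d\sum a_i\int\frac{|s_i'|^2}\kappa\,\omega_{\psi_0}^n=\frac{\sum a_i}{dM}+O\Big(\frac{\max|a_i|}{d^2}\Big).$$
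The vectors $t_i$ and their dual functionals have norm at most $1$. So the Hilbert norm making $(t_i)$ orthonormal is within a factor $\sqrt M$ of $\|\cdot\|_\phi$. The latter is within a factor $C\sqrt M\,e^{d\|\phi\|_\infty}$ of the reference Hilbert norm. Hence $|a_i|\le d\|\phi\|_\infty+C\log d$. So (2) holds with an extra error $O(M(1+\|\phi\|_\infty))$.

*Inequality (3).* Apply (B) to $F=\mathcal L^d\otimes K_X^{-1}$. The metric on $F$ induced by that of $\mathcal L$ and by $\omega^n$ has curvature at least $k\omega$, where $k=d-c$ for a fixed $c$. Use this $k$ in place of $d+n+1$. Inequality (1) is proved in the same way in local charts. The convexity in (B) remains valid for bounded subgeodesics, by positivity of direct images for singular metrics [BP]. We get
$$f(\tau)=2kM\int\phi_\tau\,\kappa\,\omega^n+O(\tau^2)\ge2kM\tau\big(E(\phi)-C\|\phi\|_\infty/d\big)+O(\tau^2),$$
and (3) follows.

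*Inequality (9).* For $0<a<1$, the envelope operator $P$ maps bounded subsets of $C^a(X)$ to bounded subsets of $C^a(X)$ [DMN, Theorem 2.7, with $K=X$]. Hence $\Lambda_d(P(\phi+tu))=O(\log d)$, uniformly in $t$ and $u$.

The proof of (5) and the rest of Section 6 are unchanged, with $(s_i)$ in place of the monomials. ∎

## 8. Examples and sharpness

**Hölder continuity of $V$.** Let $Q$ be Hölder continuous with exponent $a$. Suppose that for each $x\in K$ there is $A_x\in GL_N(\mathbb C)$ with $\|A_x^{-1}\|\le C$ and $x+A_x[0,1]^N\subset K$. This holds for closures of bounded Lipschitz domains in $\mathbb R^N$ or $\mathbb C^N$.

The extremal function of $[0,1]^N$ is at most $C|z|^{1/2}$. Comparison on $x+\rho A_x[0,1]^N$ gives
$$V(z)\le Q(x)+C\rho^a+C(|z-x|/\rho)^{1/2}\qquad(0<\rho\le1).$$
Taking $\rho=|z-x|^{1/2}$ shows that $\varpi(r)$ is bounded by a constant times a positive power of $r$. By the proof of Lemma 6, $V$ is Hölder continuous. Further examples are in [Vu, Ng, AN].

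**Polynomial growth of $B_d$.** Let $V$ and $Q$ be Hölder continuous with exponent $a$. Suppose that $\mu(B(x,r))\ge cr^\gamma$ for all $x\in K$ and $r\le1$. If $\|p\|_d=|p(x)|w(x)^d=1$, then $|p|\,w(x)^d\le C$ on $B(x,d^{-1/a})$. Cauchy's estimates give $|p|w^d\ge1/4$ on $K\cap B(x,c'd^{-1/a})$. So $B_d(\mu)\le Cd^{\gamma/2a}$.

**Theorem 1(a) and (b) are sharp in every dimension.** Let $K$ be the closed unit polydisc, $w=1$, and $\mu$ Haar measure on the torus. Then $B_d(\mu)=\sqrt{m_d}$ and
$$m_d!=Z_d(\mu)\le W_d^2\le m_d^{m_d}.$$
Hence $\delta^w(K)=1$, and both errors have exact order $m_d\log d$.

**The rate in Theorem 2 is sharp in every dimension.** On the same polydisc, let $\mu$ be normalized volume. Then $B_d(\mu)$ grows polynomially and $\mu_{eq}$ is Haar measure on the torus. The monomials are orthogonal, so
$$\int(1-|z_1|^2)\,d(\beta_d(\mu)-\mu_{eq})=\frac1{m_d}\sum_{|\alpha|\le d}\frac1{\alpha_1+2}\ge c\,\frac{\log d}d.$$

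**The powers of $d$ for Fekete points are sharp.** Let $K$ be the closed unit ball of $\mathbb C^N$ and $Q=|z|^2$. Then $\mu_{eq}$ is normalized volume on $\{|z|\le1/\sqrt2\}$. Any probability measure with $m_d$ atoms is at Wasserstein distance at least $cm_d^{-1/2N}\ge c'd^{-1/2}$ from it.

For $K=[-1,1]$ and $w=1$, the Fekete points are $\pm1$ and the critical points of the Legendre polynomial of degree $d$. Its first two nonzero coefficients give
$$\int z^2\,d(\mu_x-\mu_{eq})=\frac1{2(2d-1)}.$$

I do not know whether the logarithms are necessary for Fekete points, or whether the Sobolev index $N+1$ can be lowered.

## References

- [AN] H. Ahn, N. C. Nguyen, *Convergence speed for Fekete points on uniformly polynomially cuspidal sets*, arXiv:2408.03053.
- [Be1] R. Berman, *Analytic torsion, vortices and positive Ricci curvature*, arXiv:1006.2988.
- [Be2] R. Berman, *Sharp deviation inequalities for the 2D Coulomb gas and quantum Hall states, I*, arXiv:1906.08529.
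- [BB] R. Berman, S. Boucksom, *Growth of balls of holomorphic sections and energy at equilibrium*, Invent. Math. 181 (2010).
- [BBGZ] R. Berman, S. Boucksom, V. Guedj, A. Zeriahi, *A variational approach to complex Monge–Ampère equations*, Publ. Math. IHÉS 117 (2013).
- [BBW] R. Berman, S. Boucksom, D. Witt Nyström, *Fekete points and convergence towards equilibrium measures on complex manifolds*, Acta Math. 207 (2011).
- [Bn1] B. Berndtsson, *Curvature of vector bundles associated to holomorphic fibrations*, Ann. of Math. 169 (2009).
- [Bn2] B. Berndtsson, *A Brunn–Minkowski type inequality for Fano manifolds and some uniqueness theorems in Kähler geometry*, Invent. Math. 200 (2015).
- [BP] B. Berndtsson, M. Păun, *Bergman kernels and the pseudoeffectivity of relative canonical bundles*, Duke Math. J. 145 (2008).
- [BL] T. Bloom, N. Levenberg, *Transfinite diameter notions in $\mathbb C^N$ and integrals of Vandermonde determinants*, arXiv, December 2007.
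- [DMN] T.-C. Dinh, X. Ma, V.-A. Nguyên, *Equidistribution speed for Fekete points associated with an ample line bundle*, Ann. Sci. ÉNS 50 (2017); arXiv:1505.08050.
- [DN] T.-C. Dinh, V.-A. Nguyên, *Large deviations principle for some beta-ensembles*, arXiv:1603.03643.
- [Do] S. Donaldson, *Scalar curvature and projective embeddings, II*, Q. J. Math. 56 (2005).
- [GZ] V. Guedj, A. Zeriahi, *Degenerate Complex Monge–Ampère Equations*, EMS, 2017.
- [LO] N. Lev, J. Ortega-Cerdà, *Equidistribution estimates for Fekete points on complex manifolds*, J. Eur. Math. Soc. 18 (2016).
- [Ng] N. C. Nguyen, *Regularity of the Siciak–Zaharjuta extremal function on compact Kähler manifolds*, arXiv:2305.04171.
- [OT] T. Ohsawa, K. Takegoshi, *On the extension of $L^2$ holomorphic functions*, Math. Z. 195 (1987).
- [Ru] R. Rumely, *A Robin formula for the Fekete–Leja transfinite diameter*, Math. Ann. 337 (2007).
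- [ST] E. Saff, V. Totik, *Logarithmic Potentials with External Fields*, Springer, 1997; Appendix B by T. Bloom.
- [Vu] D.-V. Vu, *Equidistribution rate for Fekete points on some real manifolds*, arXiv:1512.08262.
- [Wu] H. Wu, *Growth rate of balls of holomorphic sections on compact Riemann surfaces*, arXiv:2604.12333.
- [Za] V. Zaharjuta, *Transfinite diameter, Chebyshev constants, and capacity for compacta in $\mathbb C^n$*, Mat. Sb. 96 (1975).
- [Ze] S. Zelditch, *Szegő kernels and a theorem of Tian*, Int. Math. Res. Not. (1998).
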